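\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\val}{\mathrm{val}}

\title{Optimal Online Embedding into Euclidean Space,\\ and a Polynomial Lower Bound for $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In an online embedding the points of a metric space arrive one at a time, and the image of each
point must be fixed on arrival. For $n$ points with aspect ratio $\Phi$, the best known distortion
into Euclidean space is $O(\log n\cdot\min\{\sqrt n,\sqrt{\log\Phi}\})$, which exceeds the known
lower bounds by up to a logarithmic factor.

We determine the optimal distortion up to a constant factor, for all $n$ and $\Phi$. It is
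$\Theta(\sqrt n)$ when the aspect ratio is unrestricted, and
$\Theta(\log^{3/2}n/\sqrt{\log\log n})$ when $\Phi=n^{\Theta(1)}$. Thus Bourgain's theorem fails
online even for polynomial aspect ratio. The embedding is deterministic, and is obtained by treating
the order of arrival as a priority ranking. We also show that online embedding into $L_1$ requires
distortion $\Omega(n^{1/6})$. Our lower bounds hold for randomized algorithms as well.
\end{abstract}

\section{Introduction}

Bourgain's theorem \cite{Bou85} embeds every $n$-point metric into Euclidean space, and hence into
$L_1$, with distortion $O(\log n)$. Linial, London and Rabinovich \cite{LLR95} showed that this is
tight, and made it a standard algorithmic tool. The embedding, however, must see the whole metric
before it can place a single point. Indyk, Magen, Sidiropoulos and Zouzias \cite{IMSZ10} introduced
\emph{online embeddings}, in which the points arrive one by one and are placed irrevocably. They gave
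a randomized embedding whose distortion is polylogarithmic in $n$ and in the \emph{aspect ratio}
$\Phi$, the ratio between the largest and the smallest distance.

Newman and Rabinovich \cite{NR20} proved that a deterministic online embedding into Euclidean space
may need distortion $\Omega(\sqrt n)$, and conjectured that polynomial distortion is attainable.
Their example has exponential aspect ratio, and in terms of $\Phi$ it gives
$\Omega(\sqrt{\log\Phi})$. Bhore, Filtser and T\'oth \cite{BFT24} confirmed the conjecture with a
deterministic embedding of distortion $O(\log n\cdot\min\{\sqrt n,\sqrt{\log\Phi}\})$. A parallel
line of work treats online embedding into random trees \cite{IMSZ10,BFU20}, recently also in a model
where distances may be decreased later \cite{CH26}.

These results leave the price of being online undetermined. For unrestricted aspect ratio it lies
between $\sqrt n$ and $\sqrt n\log n$. For polynomial aspect ratio it lies between $\log n$ and
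$\log^{3/2}n$, so that an online version of Bourgain's theorem was not ruled out. For $L_1$ the gap
is exponential, as we know of no lower bound beyond the offline $\Omega(\log n)$.

In this paper we close the Euclidean gap for every choice of the parameters. Throughout, let
\[
\lambda=\min\{n,\log\Phi\}\qquad\text{and}\qquad h=\log(4n/\lambda)~.
\]
We show that the optimal distortion is $\Theta(\min\{\Phi,\,h\sqrt{\lambda/\log h}\})$. For
unrestricted aspect ratio this is $\Theta(\sqrt n)$, and our algorithm attains it with no prior
knowledge of the input. For polynomial aspect ratio it is $\Theta(\log^{3/2}n/\sqrt{\log\log n})$,
which improves both the upper and the lower bound. The algorithm uses an estimate of $h$, but only
to gain the factor $\sqrt{\log h}$.

Our second result is that polylogarithmic distortion is impossible even in $L_1$: every online
embedding has distortion $\Omega(n^{1/6})$. Since $\ell_2$ is linearly isometric to a subspace of
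$L_1$, the upper bound $O(\sqrt n)$ applies there too. We do not determine the exponent for $L_1$.

\subsection{Overview of Techniques}

\paragraph{Upper Bound.}
Our starting point is the notion of \emph{prioritized dimension} of Elkin, Filtser and Neiman
\cite{EFN15}. Given a ranking of the points, they arrange that the coordinates created for low-ranked
points vanish on all higher-ranked ones, by adding the higher-ranked points to the sets from which
distances are measured. When the ranking is the order of arrival, this is the property an online
embedding needs. We use it in the form of a bump around each net point, capped by the distance to the
earlier net points. Raising the bumps to a logarithmic power and normalizing them, in the spirit of
\cite{JLS86}, handles one distance scale. The cost is the logarithm of the number of \emph{nearby}
net points. Around any location these numbers sum to $O(n)$ over all non-trivial scales, and this
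yields $O(\sqrt n)$.

To gain the factor $\sqrt{\log h}$ we handle $\Theta(\log h)$ consecutive scales for the price of
one. Offline, one would use that the logarithmic growth rates of balls telescope, as in measured
descent \cite{KLMN05}. Online, the growth rates keep changing. We therefore give each net point a
\emph{type}, which records the rounded sizes of its balls at the time it arrives. Within a type the
rates do telescope. There are few types, so the same bumps glue their embeddings at an additive cost.

\paragraph{Lower Bounds.}
As in \cite{NR20,BFU20}, the adversary repeatedly refines one small part of the metric. This part
inherits the expansion accumulated so far, and is forced to add to it. In Euclidean space we refine
an edge by a layered expander, a graph used by Jaffe, Lee and Moharrami \cite{JLM11} for offline lower
bounds. In $L_1$ we refine a square by gluing a second copy along its boundary, following the
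offline construction of Lee and Sidiropoulos \cite{LS11}. The analysis measures the failure of cuts
to be monotone along lines, an idea from \cite{CK10,LR10,CKN11}. What the online setting requires,
and what we prove, is an inequality for a single step that uses few points and whose gain passes to a
single smaller square.

\subsection{Organization}
Section~\ref{sec:pre} contains definitions and standard facts. The Euclidean upper and lower bounds
are proved in Section~\ref{sec:l2}, and the lower bound for $L_1$ in Section~\ref{sec:l1}.

\section{Preliminaries}\label{sec:pre}

Logarithms are to base 2, and $n,\Phi\ge2$. Let $(X,d)$ be a metric space whose points arrive in the
order $x_1,x_2,\dots$. A map $f$ from $X$ to a normed space is \emph{online} if $f(x_j)$ is determined
by the distances among $x_1,\dots,x_j$ (and by the random bits, for a randomized algorithm). Its
\emph{expansion} is the maximum of $\|f(x)-f(y)\|/d(x,y)$ over distinct $x,y$, and its
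\emph{distortion} is the expansion divided by the minimum of this ratio. The map is
\emph{non-contractive} if the minimum is at least 1. A randomized algorithm \emph{achieves} distortion
$\alpha$ on a family of inputs if, on each of them, its distortion is at most $\alpha$ with
probability at least $1/2$.

The \emph{greedy $r$-net} of a sequence keeps a point if its distance from every previously kept
point exceeds $r$. Thus every point is within distance $r$ of a net point that arrived no later than
it did. For nonzero vectors $u,v$, the triangle inequality gives
\begin{equation}\label{eq:normalize}
\Big\|\frac{u}{\|u\|}-\frac{v}{\|v\|}\Big\|\le\frac{2\|u-v\|}{\max\{\|u\|,\|v\|\}}~.
\end{equation}

We use two known facts. First, for every integer $m\ge2$ there is an 8-regular multigraph on $m^2$
vertices whose random walk matrix has norm at most $5\sqrt2/8<0.9$ on functions of mean zero
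(\cite{GG81}, see \cite[Section 8]{HLW06}). Second, for every map $g$ from a finite set $Y$ to $L_1$
there are weights $\mu(S)\ge0$ on the \emph{cuts} $S\subseteq Y$ such that
$\|g(x)-g(y)\|_1=\sum_S\mu(S)\,|1_S(x)-1_S(y)|$ for all $x,y\in Y$ (see \cite{DL97}).

\section{Online Embedding into Euclidean Space}\label{sec:l2}

In this section we prove our main result. Recall that $\lambda=\min\{n,\log\Phi\}$ and
$h=\log(4n/\lambda)\ge2$.

\begin{theorem}\label{thm:main}
The optimal distortion of an online embedding into $\ell_2$, on inputs with at most $n$ points and
aspect ratio at most $\Phi$, is
\[
\Theta\Big(\min\Big\{\Phi,\;h\sqrt{\lambda/\log h}\Big\}\Big)~.
\]
The upper bound is attained deterministically, and the lower bound holds for randomized algorithms.
\end{theorem}

The two bounds are Corollaries~\ref{cor:up} and~\ref{cor:low} below.

\subsection{Upper Bound}

\begin{theorem}\label{thm:up}
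For every integer $B\ge1$ there is a deterministic online embedding into $\ell_2$, depending only on
$B$, whose distortion on inputs with at most $n$ points and aspect ratio at most $\Phi$ is
\[
O\Big(\sqrt L\cdot\big(\log(n/L)+16^B\big)\Big)~,\qquad
\text{where } L=\min\big\{n,\lceil(\log\Phi)/B\rceil\big\}~.
\]
\end{theorem}

\begin{corollary}\label{cor:up}
Without knowing $n$ or $\Phi$, one can deterministically achieve distortion $O(h\sqrt\lambda)$, and
in particular $O(\sqrt n)$. Knowing them, one can achieve $O(\min\{\Phi,h\sqrt{\lambda/\log h}\})$.
\end{corollary}
\begin{proof}
For the first assertion take $B=1$, and note that $\sqrt\lambda\log(4n/\lambda)=O(\sqrt n)$.

For the second, mapping $x_j$ to the $j$-th unit vector gives distortion at most $\Phi$. If $\Phi<h$
then $\lambda=\log\Phi$ and $\Phi/\sqrt{\log\Phi}=O(h/\sqrt{\log h})$, so this suffices. If
$\Phi\ge h$, take $B=\max\{1,\lfloor(\log h)/4\rfloor\}$. Then $16^B=O(h)$ and $B\le\lambda$. Hence
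$L=\Theta(\lambda/\log h)$ and $\log(n/L)=O(h)$, and the bound follows.
\end{proof}

\paragraph{Proof overview.}
We split the distance scales into blocks of $B$ consecutive powers of 2, and build one map for each
block. The next lemma describes the map for the scales $1,2,\dots,2^{B-1}$. Its expansion at $x$
depends only on the number of net points near $x$, and it is locally constant when there is just one.
Call the points of the greedy 1-net of $X$ \emph{seeds}. Let $N(x)$ be the number of seeds within
distance $2^{B+7}$ of $x$ at the end of the input.

\begin{lemma}\label{lem:block}
There is a deterministic online map $F:X\to\ell_2$ such that for all $x,y\in X$:
\begin{enumerate}
\item $\|F(x)\|\le2^B$, and $F(x)=F(x_1)$ if $d(x,x_1)\le1$.
\item If $d(x,y)\ge48\cdot2^s$ for some $s\in\{0,\dots,B-1\}$, then $\|F(x)-F(y)\|\ge2^s$.
\item If $d(x,y)\le1$, then $\|F(x)-F(y)\|\le O(\log N(x)+16^B)\cdot d(x,y)$. If in addition
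$N(x)=1$, then $F(x)=F(y)$.
\end{enumerate}
\end{lemma}

We first derive the theorem, and prove the lemma in Section~\ref{sec:block}.

\begin{proof}[Proof of Theorem~\ref{thm:up}]
For $b\in\mathbb Z$ let $\delta_b=2^{bB}$. Apply Lemma~\ref{lem:block} to the metric $d/\delta_b$,
let $F_b$ be the resulting map multiplied by $\delta_b$, and let $N_b(x)$ be the corresponding count.
Define
\[
f(x)=\bigoplus_{b\in\mathbb Z}\big(F_b(x)-F_b(x_1)\big)~.
\]
By property 1, the terms vanish for large $b$ and decay geometrically as $b\to-\infty$. So $f$ is an
online map into $\ell_2$.

Fix $x\ne y$ and let $r=d(x,y)$. There are $b\in\mathbb Z$ and $0\le s<B$ with
$48\cdot2^s\delta_b\le r<96\cdot2^s\delta_b$. Property 2 gives $\|f(x)-f(y)\|\ge r/96$.

We turn to the expansion. By property 1, the blocks with $\delta_b<r$ contribute $O(4^Br^2)$ to
$\|f(x)-f(y)\|^2$. By property 3, a block with $\delta_b\ge r$ contributes nothing unless it belongs to
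$\mathcal B=\{b:N_b(x)\ge2\}$. At most one seed of block $b$ is within distance $\delta_b/2$ of $x$.
Hence, for $b\in\mathcal B$, at least $N_b(x)/2$ points $z$ satisfy
\[
\delta_b/2\le d(x,z)\le2^{B+7}\delta_b~.
\]
A given $z$ satisfies this for at most 10 values of $b$. It follows that
$\sum_{b\in\mathcal B}N_b(x)\le20n$ and $|\mathcal B|\le10n$. The same inequalities confine $\delta_b$
to an interval whose endpoints have ratio at most $2^{B+8}\Phi$, so $|\mathcal B|\le(\log\Phi)/B+10$.
Together, $|\mathcal B|\le11L$.

Now use $\log N\le\log(n/L)+\log(1+NL/n)$, and $\log^2(1+t)\le2t$ for $t\ge0$, to obtain
\[
\sum_{b\in\mathcal B}\log^2N_b(x)\le2|\mathcal B|\log^2(n/L)+\frac{4L}{n}\sum_{b\in\mathcal B}N_b(x)
\le22L\log^2(n/L)+80L~.
\]
By property 3 we conclude that $\|f(x)-f(y)\|^2=O\big(L(\log^2(n/L)+256^B)\big)\cdot r^2$.
\end{proof}

\subsubsection{Proof of Lemma~\ref{lem:block}}\label{sec:block}

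Given points $c_1,c_2,\dots$ in order of priority and a radius $r>0$, define their
\emph{prioritized bumps} by
\[
G_i(z)=\max\Big\{0,\;\min\Big\{1,\;3-\frac{d(z,c_i)}r,\;
\frac{d(z,\{c_1,\dots,c_{i-1}\})}r-1\Big\}\Big\}~,
\]
where $d(z,\emptyset)=\infty$. The function $G_i$ depends only on $c_1,\dots,c_i$. It is
$(1/r)$-Lipschitz, and it vanishes when $d(z,c_i)\ge3r$.

\begin{lemma}\label{lem:bump}
If $d(z,c_j)\le r$, then $G_i(z)=0$ for all $i>j$, and $G_i(z)=1$ for some $i\le j$.
\end{lemma}
\begin{proof}
For $i>j$ the last term in the minimum is at most 0. For the first $i$ with $d(z,c_i)\le2r$, all three
terms are at least 1.
\end{proof}

\paragraph{Types.}
When a seed $c$ arrives, let $n_s(c)$, for $0\le s\le B+6$, be the number of seeds so far (including
$c$) within distance $2^s$ of $c$. Let $\Lambda$ be the least power of 2 that is at least
$\max\{1,\log n_{B+6}(c)\}$, and let $k_s=\lfloor B\log n_s(c)/\Lambda\rfloor$. The \emph{type} of $c$
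is $\tau=(\Lambda,k_0,\dots,k_{B+6})$, and it never changes. Since
$0\le k_0\le\dots\le k_{B+6}\le B$, there are at most $2^{2B+7}$ types for each value of $\Lambda$.

For a type $\tau$ and $0\le s<B$, the \emph{$(\tau,s)$-centers} are the points of the greedy
$(4\cdot2^s)$-net of the seeds of type $\tau$. Put
\[
q_{\tau,s}=1+(k_{s+7}-k_s+1)\cdot\Lambda/B~.
\]
The differences $k_{s+7}-k_s$ sum to at most $7B$, so
\begin{equation}\label{eq:telescope}
\sum_{s=0}^{B-1}q_{\tau,s}\le B+8\Lambda~.
\end{equation}

\begin{lemma}\label{lem:pack}
At all times, a ball of radius $32\cdot2^s$ contains at most $2^{q_{\tau,s}-1}$ of the
$(\tau,s)$-centers.
\end{lemma}
\begin{proof}
Let $c_1,\dots,c_m$ be the centers in the ball, in order of arrival. They are more than $4\cdot2^s$
apart, so the sets of seeds counted by $n_s(c_1),\dots,n_s(c_m)$ are disjoint. All of these seeds are
present when $c_m$ arrives, and lie within distance $65\cdot2^s\le2^{s+7}$ of it. Hence
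$m\cdot2^{k_s\Lambda/B}\le n_{s+7}(c_m)\le2^{(k_{s+7}+1)\Lambda/B}$.
\end{proof}

\paragraph{The map.}
Form the prioritized bumps of all the seeds, in order of arrival, with radius 1. Let $\Gamma_\tau(z)$
be the largest value at $z$ of a bump whose seed has type $\tau$ (or 0 if there is none). Each
$\Gamma_\tau$ is 1-Lipschitz. By Lemma~\ref{lem:bump}, the vector $\Gamma(z)=(\Gamma_\tau(z))_\tau$
has norm at least 1. Let $\gamma(z)=\Gamma(z)/\|\Gamma(z)\|$.

Next, form the prioritized bumps $G_i$ of the $(\tau,s)$-centers, in order of arrival, with radius
$r_s=8\cdot2^s$. Suppose that $z$ is within distance 4 of a seed of type $\tau$. Then it is within
distance $4+4\cdot2^s\le r_s$ of a center, so the vector $(G_i(z)^{q_{\tau,s}})_i$ has a coordinate
equal to 1. Let $\psi_{\tau,s}(z)$ be this vector divided by its norm. Define
\[
\Psi_\tau(z)=\bigoplus_{s=0}^{B-1}2^s\,\psi_{\tau,s}(z)~,\qquad
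F(z)=\bigoplus_\tau\gamma_\tau(z)\,\Psi_\tau(z)~,
\]
where a term with $\gamma_\tau(z)=0$ is zero. Every other term is defined, since $\gamma_\tau(z)>0$
requires a seed of type $\tau$ within distance 3 of $z$.

We check that $F$ is online. A point $x$ is within distance 1 of a seed that arrived no later than
$x$. By Lemma~\ref{lem:bump}, the bumps of all future seeds vanish at $x$, so $\gamma(x)$ is known
when $x$ arrives. If $\gamma_\tau(x)>0$, then a seed of type $\tau$ within distance 3 of $x$ is
already present. So for each $s$, a $(\tau,s)$-center within distance $r_s$ of $x$ is already
present, and the bumps of all future centers vanish at $x$ as well.

\paragraph{Properties 1 and 2.}
We have $\|F(x)\|=\|\Psi_\tau(x)\|=(\sum_{s<B}4^s)^{1/2}\le2^B$. The point $x_1$ is the first seed, and
the first center of its type at every scale. If $d(x,x_1)\le1$, then by Lemma~\ref{lem:bump} only the
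bumps of $x_1$ take part in $F(x)$, so $F(x)=F(x_1)$.

If $d(x,y)\ge48\cdot2^s=6r_s$, then no bump of a $(\tau,s)$-center is positive at both $x$ and $y$. The
scale-$s$ parts of $F(x)$ and $F(y)$ are then orthogonal vectors of norm $2^s$, which gives
property 2.

\paragraph{Property 3.}
Let $d(x,y)\le1$ and $N=N(x)$. Every bump that takes part in $F(x)$ or $F(y)$ belongs to a seed within
distance $3r_{B-1}+1\le2^{B+7}$ of $x$. If $N=1$, all the normalized vectors above are therefore the
same coordinate vectors for $x$ and for $y$, and $F(x)=F(y)$.

Assume $N\ge2$, and let $\mathcal T$ be the set of types $\tau$ with $\gamma_\tau(x)>0$ or
$\gamma_\tau(y)>0$. Each such type has a seed $c$ within distance 4 of both $x$ and $y$. So
$\Psi_\tau$ is defined at both points, and $n_{B+6}(c)\le N$. Hence $\Lambda\le2\log N$ and
$|\mathcal T|\le2^{2B+8}\log N$. By \eqref{eq:normalize},
\begin{equation}\label{eq:gamma}
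\|\gamma(x)-\gamma(y)\|\le2\sqrt{|\mathcal T|}\cdot d(x,y)\le32\cdot2^B\sqrt{\log N}\cdot d(x,y)~.
\end{equation}

Fix $\tau\in\mathcal T$ and $s$. Write $q=q_{\tau,s}$, $u_i=G_i(x)^q$ and $v_i=G_i(y)^q$. For
$a\in[0,1]$ we have $a^{q-1}\le2a^q+2^{1-q}$, as one sees by comparing $a$ with $1/2$. The mean value
theorem thus gives
\[
|u_i-v_i|\le\frac{q\cdot d(x,y)}{r_s}\,\big(2u_i+2v_i+2^{1-q}\big)~.
\]
By Lemma~\ref{lem:pack}, at most $2^{q-1}$ indices have $u_i+v_i>0$. Since $\|u\|\ge1$, it follows that
$\|u-v\|\le5q\cdot d(x,y)\max\{\|u\|,\|v\|\}/r_s$. By \eqref{eq:normalize},
$2^s\|\psi_{\tau,s}(x)-\psi_{\tau,s}(y)\|\le2q\cdot d(x,y)$. Summing over $s$ with
\eqref{eq:telescope},
\begin{equation}\label{eq:Psi}
\|\Psi_\tau(x)-\Psi_\tau(y)\|\le2(B+16\log N)\cdot d(x,y)~.
\end{equation}
Finally, as $\gamma(x)$ is a unit vector,
\[
\|F(x)-F(y)\|\le\max_{\tau\in\mathcal T}\|\Psi_\tau(x)-\Psi_\tau(y)\|+2^B\|\gamma(x)-\gamma(y)\|~.
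\]
Property 3 follows from \eqref{eq:gamma}, \eqref{eq:Psi} and $4^B\sqrt{\log N}\le16^B+\log N$. This
completes the proof of Lemma~\ref{lem:block}.\qed

\subsection{Lower Bound}

\begin{theorem}\label{thm:low}
Let $L,D\ge1$ be integers. If a randomized online embedding into $\ell_2$ achieves distortion $\alpha$
on inputs with at most $L\cdot36^D$ points and aspect ratio at most $(4D)^L$, then
$\alpha\ge D\sqrt{L/80}$.
\end{theorem}

\begin{corollary}\label{cor:low}
On inputs with at most $n$ points and aspect ratio at most $\Phi$, every randomized online embedding
into $\ell_2$ has distortion $\Omega(\min\{\Phi,h\sqrt{\lambda/\log h}\})$.
\end{corollary}
\begin{proof}
If $n/\lambda<36$ then $h=O(1)$, and we take $D=1$ and $L=\lfloor\lambda/36\rfloor$. Otherwise
$\lambda=\log\Phi$, and $D_0=\lfloor\log_{36}(n/\lambda)\rfloor$ is $\Theta(h)$. If $\Phi\ge4D_0$, take
$D=D_0$ and $L=\lfloor\lambda/\log(4D_0)\rfloor$. If $\Phi<4D_0$, take $D=\lfloor\Phi/4\rfloor$ and
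$L=1$. In each case $L\cdot36^D\le n$ and $(4D)^L\le\Phi$. When a choice gives $L=0$ or $D=0$, the
claimed bound is $O(1)$ and holds trivially.
\end{proof}

We begin with an argument that will also be used for $L_1$. A \emph{refinement process} starts with
an object $C_0$, called a cell, and runs for $L$ rounds. Round $i$ reveals a batch of points determined
by $C_0,\dots,C_{i-1}$, and then draws a random cell $C_i$, independently of the algorithm. A cell $C$
has a value $\val(C,g)\ge0$ under a map $g$. For $C_i$ this value depends only on the images of the
points of the first $\max\{i,1\}$ rounds, and $\val(C,tg)$ is non-decreasing in $t>0$.

\begin{lemma}\label{lem:zoom}
Suppose that for every $i\ge1$, every outcome of $C_0,\dots,C_{i-1}$, and every non-contractive map $g$
with expansion at most $\alpha$ on the points of the first $i$ rounds,
\[
\val(C_i,g)\le A\ \text{ always},\qquad\text{and}\qquad
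\E[\val(C_i,g)]\ge\val(C_{i-1},g)+\beta~,
\]
where $\beta>0$. If a randomized online embedding achieves distortion $\alpha$ on the inputs produced
by the process, then $A\ge\beta L/2$.
\end{lemma}
\begin{proof}
Fix the random bits of the algorithm so that its map $f$ has distortion at most $\alpha$ with
probability at least $1/2$ over the process. Call round $i$ \emph{good} if $f$ has distortion at most
$\alpha$ on the points of the first $i$ rounds, and let $\kappa_i$ be the minimum of
$\|f(x)-f(y)\|/d(x,y)$ over these points. Let $W_0=0$. For $i\ge1$ let $W_i=\val(C_i,f/\kappa_i)$ if
round $i$ is good, and $W_i=A$ otherwise. Then $W_i\le A$.

Condition on $C_0,\dots,C_{i-1}$. Since $f$ is online, this determines the images of the points of the
first $i$ rounds. If round $i$ is not good then $W_i\ge W_{i-1}$. If it is good then so are the earlier
rounds, and $\kappa_i\le\kappa_{i-1}$ when $i>1$. So the conditional expectation of $W_i$ is at least
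$\val(C_{i-1},f/\kappa_i)+\beta\ge W_{i-1}+\beta$. Each round is good with probability at least $1/2$,
and hence $A\ge\E[W_L]\ge\beta L/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
Let $H$ be the expander of Section~\ref{sec:pre} on $9^D$ vertices, and let $T=4D$. We define a graph
$K$ with unit edge lengths and layers $0,\dots,T$. Layer 0 is a single vertex $s$, layer $T$ is a
single vertex $t$, and every other layer is a copy of $V(H)$. Join $s$ to all of layer 1, and $t$ to all
of layer $T-1$. Join consecutive copies of $V(H)$ according to the edges of $H$. Let
$s=z_0,z_1,\dots,z_T=t$ be the random path in which $z_1$ is uniform and $z_1,\dots,z_{T-1}$ follow the
random walk on $H$. Each $z_i$ is uniform in its layer.

We claim that every non-contractive $g:K\to\ell_2$ satisfies
\begin{equation}\label{eq:gadget}
\frac1T\sum_{i=0}^{T-1}\E\|g(z_{i+1})-g(z_i)\|^2\ge\frac{\|g(s)-g(t)\|^2}{T^2}+\frac{D^2}{40}~.
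\end{equation}
Let $m_i=\E g(z_i)$ and $V_i=\E\|g(z_i)-m_i\|^2$, and consider a layer $i$ with $D\le i\le3D$. A ball
of radius $D-1$ in $H$ has at most $8^D/7\le9^D/2$ vertices. A path between two vertices of layer $i$
either projects to a walk in $H$, or visits $s$ or $t$ and has length at least $2D$. So two
independent uniform vertices of the layer are at distance at least $D$ with probability at least
$1/2$, and $V_i\ge D^2/4$. For $D\le i<3D$, the spectral bound applied to each coordinate gives
\[
\E\|g(z_{i+1})-g(z_i)\|^2\ge\|m_{i+1}-m_i\|^2+0.1\,(V_i+V_{i+1})\ge\|m_{i+1}-m_i\|^2+D^2/20~.
\]
These are half of the steps. For every other step, the left side is at least $\|m_{i+1}-m_i\|^2$ by
convexity. Also by convexity, the average of $\|m_{i+1}-m_i\|^2$ is at least $\|g(s)-g(t)\|^2/T^2$.
This proves \eqref{eq:gadget}.

In our refinement process the cells are edges, and
$\val(\{u,v\},g)=\|g(u)-g(v)\|^2/d(u,v)^2$. The cell $C_0=\{x_1,x_2\}$ has length 1, and is revealed in
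the first round. Round $i$ attaches a copy of $K$ with edge length $T^{-i}$, identifying $s,t$ with the
ends of $C_{i-1}$, and reveals its vertices. The cell $C_i$ is the edge $\{z_j,z_{j+1}\}$ of this copy,
for a uniformly random $j$. The metric is the shortest path metric. The distance from $s$ to $t$ in the
copy equals the length of $C_{i-1}$, so attaching it changes neither the old distances nor the
distances inside the copy.

By \eqref{eq:gadget}, Lemma~\ref{lem:zoom} applies with $A=\alpha^2$ and $\beta=D^2/40$, and gives
$\alpha^2\ge LD^2/80$. The input has $2+L(T-1)9^D\le L\cdot36^D$ points. Every point lies on a
shortest path from $x_1$ to $x_2$, so the diameter is 1 and the aspect ratio is at most $T^L$.
\end{proof}

\section{Online Embedding into $L_1$}\label{sec:l1}

In this section we show that the distortion remains polynomial when the target is $L_1$.

\begin{theorem}\label{thm:l1}
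Every randomized online embedding of $n$-point metrics into $L_1$ has distortion $\Omega(n^{1/6})$.
\end{theorem}

\paragraph{Proof overview.}
The cells are now squares, and the value of a square is the average stretch of its chords. We glue a
second copy of the square along its boundary. The embedding must separate a point in the middle of
the square from its twin in the other copy. Consider a cut that does so, and a chord through the
point. If the ends of the chord are on the same side of the cut, then in one of the two copies the
chord crosses the cut twice, and subdividing the chord increases its stretch. We show that such chords
are common enough to raise the value by $\Omega(1/\alpha)$ per round, where $\alpha$ is the distortion.
As the value is $O(\alpha)$, this can continue for only $O(\alpha^2)$ rounds.

\paragraph{The process.}
Given $\alpha\ge1$, set
\[
k=3\lceil32\alpha\rceil~,\qquad q=\lceil864\alpha\rceil~,\qquad M=\lceil768\alpha q\rceil~.
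\]
The \emph{marks} of a square are the points that divide each side into $M$ equal parts, including the
corners. We measure lines in the plane by $d\ell=d\theta\,dt$, where $\theta\in[0,\pi)$ is the
direction and $t$ is the offset. The lines that meet a square of side $a$ have measure $4a$. For such a
square $Q$ and a line $\ell$ meeting it, let $u_\ell,v_\ell$ be the marks nearest to the two ends of the
chord $\ell\cap Q$. (We ignore sets of lines of measure zero.) Define
\[
\val(Q,g)=\frac1{a^2}\int\|g(u_\ell)-g(v_\ell)\|_1\,d\ell~.
\]

The first cell is a Euclidean unit square. In a round with current cell $Q$, we glue a new copy $Q'$
to $Q$ along the boundary $\partial Q$, and use the length metric on the resulting space. Folding $Q'$
onto $Q$ preserves lengths of paths, so old distances do not change and $Q'$ is isometric to $Q$. We
write $z'\in Q'$ for the twin of $z\in Q$. Since $Q'$ meets the old space only in $\partial Q$, we have
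$d(z,z')\ge d(z,\partial Q)$. Divide each of $Q,Q'$ into $k^2$ equal squares, called \emph{children},
and reveal all marks of all children. These include the marks of $Q$. The next cell is a uniformly
random child.

\begin{lemma}\label{lem:fold}
Let $g$ be a non-contractive map into $L_1$, with expansion at most $\alpha$, on the marks of the
children. Then a uniformly random child $C$ satisfies $\E[\val(C,g)]\ge\val(Q,g)+1/(96q)$.
\end{lemma}

The proof of the lemma is given in Section~\ref{sec:fold}.

\begin{proof}[Proof of Theorem~\ref{thm:l1}]
Under a map of expansion at most $\alpha$, every square has value at most $4\sqrt2\,\alpha\le6\alpha$.
Apply Lemma~\ref{lem:zoom} with $A=6\alpha$ and $\beta=1/(96q)$. It shows that no algorithm achieves
distortion $\alpha$ on the process with $L=\lfloor1152\alpha q\rfloor+1=O(\alpha^2)$ rounds. Each round
reveals $O(k^2M)=O(\alpha^4)$ points, so the input has $O(\alpha^6)$ points.
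\end{proof}

\subsection{Proof of Lemma~\ref{lem:fold}}\label{sec:fold}

By scaling, assume $Q=[0,1]^2$. For a point $p$ on the boundary of a child, let $[p]$ be the nearest
mark of that child. Adjacent children agree on this rounding. For a line $\ell$, let $p_0,\dots,p_m$ be
the successive points at which it crosses boundaries of children of $Q$. Note that $p'_0=p_0$ and
$p'_m=p_m$. Define the \emph{excess} of $\ell$ by
\[
\Delta(\ell)=\sum_{i=1}^m\Big(\|g([p_i])-g([p_{i-1}])\|_1+\|g([p'_i])-g([p'_{i-1}])\|_1\Big)
-2\|g([p_0])-g([p_m])\|_1~,
\]
and let $\Delta=\int\Delta(\ell)\,d\ell$. There are $2k^2$ children, each of side $1/k$, so
\[
\E[\val(C,g)]=\int\|g([p_0])-g([p_m])\|_1\,d\ell+\frac\Delta2\ge\val(Q,g)-\frac{8\alpha}M+\frac\Delta2~.
\]
The inequality holds because $[p_0]$ and $[p_m]$ are within distance $1/M$ of the marks used in
$\val(Q,g)$, and the lines have total measure 4. Since $8\alpha/M\le1/(96q)$, it remains to prove
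that $\Delta\ge1/(24q)$.

Decompose $g$ into cuts with weights $\mu(S)$. Let $\Delta_S(\ell)\ge0$ and $\Delta_S$ be the above
quantities for the map $1_S$, so that $\Delta=\sum_S\mu(S)\Delta_S$. A cut $S$ colors each
$p\in\partial Q$ by $1_S([p])$. Let $J_S$ be the number of \emph{jumps}, that is, points of
$\partial Q$ at which the color changes. Summing the expansion bound over consecutive marks along
$\partial Q$ gives
\begin{equation}\label{eq:jumps}
\sum_S\mu(S)J_S\le4\alpha~.
\end{equation}

The \emph{core} is the square $[1/3,2/3]^2\subset Q$, which is a union of children. Say that $S$
\emph{splits} a child $C$ of the core if $1_S$ is constant on the marks of $C$, and takes the opposite
constant value on the marks of its twin $C'$. The cuts that separate a given corner of $C$ from its
twin have weight at least $1/3$. The cuts that are not constant on the marks of $C$ have weight at
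most $4\alpha/k$, and likewise for $C'$. So the cuts that split $C$ have weight at least
$1/3-8\alpha/k\ge1/4$. Let $\pi_S$ be the fraction of the children of the core that $S$ splits. Then
\begin{equation}\label{eq:split}
\sum_S\mu(S)\pi_S\ge1/4~.
\end{equation}

We claim that every cut $S$ satisfies
\begin{equation}\label{eq:cut}
\pi_S\le3q\Delta_S+27J_S/q~.
\end{equation}
Given this, \eqref{eq:jumps} and \eqref{eq:split} yield
$1/4\le3q\Delta+108\alpha/q\le3q\Delta+1/8$, as required.

To prove \eqref{eq:cut}, choose $z$ uniformly in the core. Independently, choose points
$w_1,\dots,w_q$ equally spaced along $\partial Q$, with a uniformly random shift. Let $\ell_j$ be the
line through $w_j$ and $z$. For $w\in\partial Q$, let $\iota_z(w)$ be the other end of the chord from
$w$ through $z$. The map $\iota_z$ is a homeomorphism of $\partial Q$. The point $z$ lies in a split
child with probability $\pi_S$, and then one of the following two events occurs.

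\paragraph{Case 1:} $z$ lies in a split child, and for some $j$ the points $w_j$ and $\iota_z(w_j)$
have the same color.

The line $\ell_j$ crosses the boundary of the split child. In one of the copies $Q,Q'$, the value of
$1_S$ at the rounded crossing point differs from the common color of the two ends. Hence
$\Delta_S(\ell_j)\ge2$.

For a uniformly random $j$, the point $w_j$ is uniform on $\partial Q$. Seen from $z$, each side of $Q$
is at distance at least $1/3$, and each point of $\partial Q$ is at distance at most $\sqrt8/3$. So
given $z$, the direction of $w_j$ from $z$ has density at most $\frac14\cdot\frac{8/9}{1/3}=\frac23$,
and the direction of the unoriented line $\ell_j$ has density at most $4/3$. The point $z$ has density 9,
and a chord of the core has length at most $\sqrt2/3$. Therefore $\ell_j$ has density at most
$\frac43\cdot9\cdot\frac{\sqrt2}3<6$ with respect to $d\ell$. By Markov's inequality and a union bound
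over $j$, this case has probability at most $q\cdot6\cdot\Delta_S/2=3q\Delta_S$.

\paragraph{Case 2:} For every $j$, the points $w_j$ and $\iota_z(w_j)$ have different colors.

Fix $w_1,\dots,w_q$, which divide $\partial Q$ into arcs of length $4/q$. The union of the segments
from a fixed point of $Q$ to the points of one arc has area at most $\frac12\cdot\sqrt2\cdot\frac4q\le3/q$.
Call such a set a \emph{fan}. We show that $z$ is confined to at most $J_S$ fans, chosen independently
of $z$.

Suppose first that some arc $I$ has ends of different colors, and fix it. Then the ends of $\iota_z(I)$
also have different colors, so $\iota_z(I)$ contains a jump $b$. Thus $z$ lies in the fan from $b$ to
$I$, and there are $J_S$ choices for $b$. Suppose instead that all the $w_j$ have the same color. Then
$\iota_z(w_1)$ has the other color, so it lies in an arc $I$ with a jump in its interior. Thus $z$ lies
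in the fan from $w_1$ to $I$, and there are at most $J_S$ choices for $I$. The core has area $1/9$, so
this case has probability at most $27J_S/q$.

\medskip
The two cases together give \eqref{eq:cut}, which completes the proof of Lemma~\ref{lem:fold}.\qed

\end{document}
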